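# Spectral characterization of manifolds with and without boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give operator-theoretic axioms that characterize the commutative spectral triples defined by first-order elliptic differential operators with local self-adjoint elliptic boundary conditions on compact manifolds with boundary. This is a converse to the construction of Iochum and Levy, and it answers a question of Battisti and Seiler. For closed manifolds we prove that three of Connes' axioms (order one, regularity and finiteness) already force the algebra to be $C^\infty(M)$. The dimension and orientability axioms, the Dixmier trace and strong regularity are not needed.

## 1. Introduction

### 1.1 Earlier work

A *triple* $(A,H,D)$ consists of a commutative unital $*$-algebra $A$ of bounded operators on a Hilbert space $H$ and a self-adjoint operator $D$, such that each $a\in A$ preserves $\operatorname{Dom}D$ and $c(a):=[D,a]$ is bounded. We do not assume that the resolvent is compact.

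Let $H^s$ be the scale of spaces with norms $\|\xi\|_s=\|(1+D^2)^{s/2}\xi\|$. Put $H^\infty=\bigcap H^s$ and $H^{-\infty}=\bigcup H^s$. Inner products are antilinear in the first variable.

Three of Connes' axioms [1] are the following, with $\mathcal E=H^\infty$.

- **(O) Order one.** $[c(a),b]=0$ for all $a,b\in A$.
- **(R) Regularity.** Each $a$ and each $c(a)$ lies in the domain of every power of $\delta=[|D|,\cdot\,]$.
- **(F) Finiteness.** $\mathcal E$ is an $A$-submodule of $H$ isomorphic to $eA^d$, where $e=e^*=e^2\in M_d(A)$. With $(\xi|\eta)=\sum\xi_j^*\eta_j$, there is a linear functional $\mu$ on $A$ such that $\langle\xi,\eta\rangle=\mu((\xi|\eta))$.

Connes also requires that the singular values of the resolvent be $O(k^{-1/p})$, that $\mu(a)$ be the Dixmier trace of $a|D|^{-p}$, and that some Hochschild $p$-cycle be represented by $1$ or by a grading.

His reconstruction theorem [2] says that $A=C^\infty(M)$ for a closed oriented manifold $M$. It assumes all these axioms and two strengthenings: every $A$-endomorphism of $H^\infty$ is regular (*strong regularity*), and the cycle is antisymmetric. A variant replaces strong regularity by a multiplicity hypothesis. The theorem followed work of Rennie and Várilly [10]. Ćaćić [9] weakened the orientability axiom to cover Dirac-type operators on oriented manifolds, by reduction to Connes' theorem.

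For manifolds with boundary, Connes [3] proposed *boundary-even* triples, whose grading need not preserve $\operatorname{Dom}D$. Chamseddine and Connes [4] showed that the spectral action with chiral boundary conditions gives the gravitational boundary term. Iochum and Levy [5] constructed triples over $C^\infty(M)$ from local elliptic boundary conditions, but had to pass to a subalgebra to obtain (R). Battisti and Seiler [6] found that the regular triples given by Atiyah–Patodi–Singer conditions collapse the boundary and can violate (F). They left open the problem of finding a notion of spectral triple that reconstructs manifolds with boundary. Frameworks using symmetric operators appear in [7, 8]. I know of no earlier reconstruction theorem with boundary.

### 1.2 Results

Call a triple *geometric* if it is unitarily equivalent to $(C^\infty(M),L^2(M,E),P_F)$, where:

- $M$ is a compact smooth manifold with possibly empty boundary, equipped with a smooth positive density (its components may have different dimensions);
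- $P$ is a first-order elliptic differential operator on a Hermitian bundle $E$;
- $F\subset E|_{\partial M}$ is a smooth subbundle satisfying the Shapiro–Lopatinski condition;
- the realization $P_F$, on sections of Sobolev order one with boundary values in $F$, is self-adjoint.

These are the triples of [5] with $P$ differential.

When there is a boundary, $H^\infty$ is not an $A$-module and must be enlarged. Given a bounded operator $\gamma$ commuting with $A$, put
$$\mathcal E^k=H^k+\gamma H^k,\qquad \mathcal E=\bigcap_{k\ge0}\mathcal E^k,\qquad \mathcal E_D=\mathcal E\cap\operatorname{Dom}D .$$
We impose (F) on this space $\mathcal E$. A linear map $L:\mathcal E\to\mathcal E$ is *of first order* if $[[L,a],b]=0$ for all $a,b\in A$. We replace (R) by two axioms.

- **(S) Smoothness.** For all $k$, $\gamma\mathcal E^k\subset\mathcal E^k$ and $(D+i)^{-1}\mathcal E^k\subset\mathcal E^{k+1}$. Moreover $D|_{\mathcal E_D}$ extends to a linear map $\mathcal D:\mathcal E\to\mathcal E$ with $[\mathcal D,a]=c(a)$.
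- **(E) Ellipticity.** Every first-order $L$ satisfies $\|L\xi\|\le C_L\|\xi\|_1$ on $\mathcal E_D$.

For $\gamma=1$ we have $\mathcal E=H^\infty$, and (S) is automatic. If $\gamma$ is a grading that anticommutes with $D$ on the dense space $\operatorname{Dom}D\cap\gamma\operatorname{Dom}D$, then $\mathcal D(\xi+\gamma\eta)=D\xi-\gamma D\eta$ is the required extension. In that case (S) reduces to the condition on the resolvent.

**Theorem A.** *A triple is geometric if and only if it satisfies (O), (F), (S) and (E) for some $\gamma$.*

If in addition $c(a)^2\in A$ for all real $a$, then $g(da,da)=-c(a)^2$ is a Riemannian metric and $P$ is of Dirac type. Nonlocal boundary conditions are outside the scope of the theorem.

**Theorem B.** *A triple satisfying (O), (R) and (F), with $\mathcal E=H^\infty$, is geometric, and $M$ has no boundary.*

Every closed manifold, orientable or not, arises in Theorem B from $d+d^*$.

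**Corollary C.** *Connes' five axioms in their original form, without strong regularity or antisymmetry, imply that $A=C^\infty(M)$ for a closed oriented $p$-manifold $M$.*

In [2] the Hochschild cycle supplies the charts, and their injectivity comes from the Dixmier trace and Voiculescu's theorem. We keep Connes' idea of exponentiating derivations, but obtain charts in other ways. For Theorem A we construct an integral manifold through a point and show that waves from that point cannot leave it. Since those waves fill a neighbourhood, the integral manifold is a neighbourhood. For Theorem B we prove a monotonicity formula, which shows that a point is isolated in its coordinate fibre.

## 2. Preliminaries

This section assumes (O), (F) and (S). It applies to Theorem B with $\gamma=1$.

### 2.1 The bundle and the smooth functions

Let $X$ be the spectrum of the norm closure of $A$. The projection $e$ defines a Hermitian bundle $E$ on $X$, and $\mathcal E$ consists of continuous sections. The columns $e_j$ of $e$ satisfy $\xi=\sum(e_j|\xi)e_j$.

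Since $\mathcal E\supset H^\infty$ is dense, the rank $\tau=\sum(e_j|e_j)$ vanishes nowhere. It takes finitely many values, so it is invertible in $A$. The formula $\mu(a)=\sum\langle e_j,\tau^{-1}ae_j\rangle$ shows that $\mu$ is a positive Radon measure. Thus $H=L^2(X,E,\mu)$, and $\mu$ has full support. The algebra $\operatorname{End}\mathcal E=eM_d(A)e$ acts by bounded operators and contains $\gamma$ and every $c(a)$.

Let $\mathcal V$ be the span of the derivations
$$V_{\xi\eta}(f)=(\xi|c(f)\eta),\qquad \xi,\eta\in\mathcal E.$$
It is an $A$-module closed under conjugation. The real and imaginary parts of the matrix entries of $c$ give finitely many real generators $V_i$ of $\mathcal V$, with $c(f)=\sum(V_if)T_i$ and $T_i\in\operatorname{End}\mathcal E$. For $\xi\in\mathcal E_D$,
$$D(f\xi)=fD\xi+\sum_i(V_if)T_i\xi. \tag{1}$$

Since $D$ is closed and $\mathcal E_D$ is dense, the map $f\mapsto(V_if)_i$ is closable in $L^2(\mu)$. Let $W^1$ be the domain of its closure. For $f\in W^1$ and $\xi\in\mathcal E_D$ we have $f\xi\in\operatorname{Dom}D$, and (1) holds. Define Hilbert spaces
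$$W^{k+1}=\{f\in W^1:V_if\in W^k\text{ for all }i\}.$$

Each $\mathcal E^k$ is a Hilbert space, as a quotient of $H^k\oplus H^k$. So $\mathcal E$ is a Fréchet space in which $H^\infty+\gamma H^\infty$ is dense. The inclusion $\mathcal E\to C(X,E)$ is continuous by the closed graph theorem. Hence
$$E_x=\{\xi(x)+\gamma\eta(x):\xi,\eta\in H^\infty\}\qquad(x\in X). \tag{2}$$
For $w\in E_y$, define $\ell_{y,w}\in H^{-\infty}$ by $\langle\ell_{y,w},\xi\rangle=(w|\xi(y))$. For $|w|\le1$ these elements are uniformly bounded in a single space $H^s$.

The next lemma adapts [2, §2].

**Lemma 1.** *$A=\bigcap W^k$, and $A$ is stable under smooth functions of finitely many real elements.*

*Proof.* Put $W^\infty=\bigcap W^k$, and let $\tilde A$ be the algebra of smooth functions of real elements of $A$. Polynomial approximation and the Leibniz rule show that $W^\infty$ is an $\tilde A$-module.

By (2) and compactness, there are finitely many $\xi_\alpha\in H^\infty$ such that the $\xi_\alpha$ and $\gamma\xi_\alpha$ span every fibre. Inverting their frame operator, we write each element of $\mathcal E$ as an $\tilde A$-combination of them. So the span $\mathcal S$ of $W^\infty\mathcal E$ is spanned by vectors $f\xi_\alpha$ and $\gamma f\xi_\alpha$ with $f\in W^\infty$.

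By (1), $(D+i)f\xi_\alpha\in\mathcal S$. Axiom (S) and induction give $\mathcal S\subset\mathcal E^k$ for all $k$. Hence $f\tau=\sum(e_j|fe_j)\in A$ for $f\in W^\infty$. Thus $\tilde A\subset W^\infty=A$. ∎

So $A$ is a Fréchet algebra with partitions of unity. By the closed graph theorem, its topology is given by the seminorms $\|V_{i_1}\cdots V_{i_k}f\|_\infty$, and $\mathcal E\cong eA^d$ topologically. In particular $\mathcal D$ is continuous. Derivations and first-order operators do not enlarge supports. Every derivation obeys the chain rule, by Hadamard's lemma.

### 2.2 The interior and divergences

Put
$$F_x=\{\xi(x):\xi\in\mathcal E_D\},\qquad X^\circ=\{x:F_x=E_x\},\qquad \partial X=X\setminus X^\circ .$$
The set $X^\circ$ is open. The projection onto $F_x$ is a Borel function of $x$ and fixes the dense subspace $\mathcal E_D$, so it is the identity almost everywhere. Thus $\mu(\partial X)=0$ and $X^\circ$ is dense.

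Elements of $\mathcal E$ supported in $X^\circ$ lie in the module $\mathcal E_D$, by a partition of unity. Since $\mathcal D$ is local, they lie in $H^\infty$.

For $V=V_{\xi\eta}$ and $\operatorname{div}V=(\xi|\mathcal D\eta)-(\mathcal D\xi|\eta)$, we have
$$\langle\xi,\mathcal D(f\eta)\rangle-\langle\mathcal D\xi,f\eta\rangle=\int(Vf+f\operatorname{div}V)\,d\mu. \tag{3}$$
If $f$ is supported in $X^\circ$, we may cut off $\xi$ as well, and the left side vanishes. So every $V\in\mathcal V$ has a unique divergence $\operatorname{div}V\in A$ such that, with $\tilde V=V+\operatorname{div}V$, the functional
$$\nu_V(f)=\int\tilde Vf\,d\mu$$
vanishes on functions supported in $X^\circ$. Note that $\nu_{bV}(f)=\nu_V(bf)$.

Call a real tuple $a=(a_1,\dots,a_n)$ in $A$ a *chart at $x$* if the following hold.

- It maps a neighbourhood of $x$ homeomorphically onto a neighbourhood of $0=a(x)$ in $\mathbb R^n$ if $x\in X^\circ$, or in $\{s_n\ge0\}$ if $x\in\partial X$. In the second case $\partial X$ corresponds to $\{s_n=0\}$.
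- Every $f\in A$ is a smooth function of $a$ on this neighbourhood.
- There are real $\partial_j\in\mathcal V$ with $\partial_ja_k=\delta_{jk}$ near $x$.

**Lemma 2.** *If every point has a chart, then $X$ is a smooth manifold with boundary $\partial X$, $A=C^\infty(X)$ and $\mathcal E=C^\infty(X,E)$. Moreover $\mathcal D$ is a first-order differential operator and $\mu$ is a smooth positive density.*

*Proof.* The charts are smoothly compatible. Lemma 1 and a partition of unity give $A=C^\infty(X)$. Derivations of $C^\infty(X)$ are vector fields, so first-order maps are differential operators. In the interior of a chart, $\partial\mu/\partial s_j=(\operatorname{div}\partial_j)\mu$ as distributions. Hence $\mu$ has a smooth density there. Integrating these equations along lines shows that the density is positive and smooth up to the boundary. ∎

### 2.3 Evolution equations

The next lemma is a form of the commutator theorem of Nelson and Faris–Lavine [12].

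**Lemma 3.** *Let $k\ge1$. Suppose the linear map $L:H^\infty\to H^k$ satisfies $\|L\xi\|\le C\|\xi\|_1$ and $|\operatorname{Re}\langle L\xi,\xi\rangle_s|\le C\|\xi\|_s^2$ for $s=0,k$. For $u_0\in H^k$, the equation $u'=Lu$, $u(0)=u_0$ has a unique solution that is locally bounded in $H^k$ and locally Lipschitz in $H$. It satisfies $\|u(t)\|_s\le e^{C|t|}\|u_0\|_s$ for $s=0,k$.*

*Proof.* Let $\Pi_N$ be the spectral projection of $D$ on $[-N,N]$. The solutions of $u_N'=\Pi_NLu_N$, $u_N(0)=\Pi_Nu_0$ obey the stated bounds and are locally equi-Lipschitz in $H$. A weak limit solves the equation. The estimate with $s=0$ extends to $H^1$ and gives uniqueness. ∎

We also use finite propagation speed, in the manner of Hilsum (see [2, §12]). Let $P$ be symmetric and $u'=iPu$. Let $z$ be bounded and self-adjoint, and suppose that $e^{\lambda z}$ preserves the domain of $P$, with $[P,e^{\lambda z}]=\lambda[P,z]e^{\lambda z}$. For $w=e^{\lambda z}u$,
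$$\Big|\frac d{dt}\|w\|^2\Big|\le2|\lambda|\,|\langle w,[P,z]w\rangle| .$$
Gronwall's inequality and the limits $\lambda\to\pm\infty$ give:

**(FP)** *If $|\langle w,[P,z]w\rangle|\le M\|w\|^2$ for all these $w$, then the endpoints of the spectral support of $u(t)$ with respect to $z$ move at speed at most $M$.*

Let $\mathcal G_r$ be the space of functions $g(\lambda)=\int\varphi(t)e^{it\lambda}dt$ with $\varphi\in C_c^\infty(-r,r)$. We write $g(P)=\int\varphi(t)e^{itP}dt$.

## 3. Proof of Theorem A

In §§3.1–3.6 we assume (O), (F), (S) and (E).

### 3.1 Cotangent spaces

By (E), each map $\xi\mapsto(\eta|\xi)$ with $\eta\in\mathcal E$ is bounded from $H^1$ to $W^1$.

Let $Y$ be any derivation of $A$. The map $\xi\mapsto\sum_jY((e_j|\xi))e_j$ is of first order. Apply (E) to $e^{i\lambda f}b\xi$, with $f$ real, $b\in A$ and $\xi\in\mathcal E_D$, and let $\lambda\to\infty$. This gives $\|b(Yf)\xi\|\le C_Y\|b\,c(f)\xi\|$. Since $b$ is arbitrary and $X^\circ$ is dense,
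$$|Yf(y)|\,|v|\le C_Y\,|c(f)(y)v|\qquad(y\in X,\ v\in E_y,\ f\text{ real}). \tag{4}$$

Let $T_y^*$ be the space of real elements of $A$ modulo those with $c(f)(y)=0$, and write $df$ for the class of $f$. This space is finite-dimensional. By (4), each real derivation defines a vector in its dual $T_y$. The $V_i$ span $T_y$. Again by (4), **$c(\zeta)$ is invertible for every nonzero $\zeta\in T_y^*$.**

### 3.2 Wave neighbourhoods

Fix $x\in X$. By (2), some $\ell=\ell_{x,v}$ is nonzero. For $g\in\mathcal G_r$ we have $g(D)\ell\in H^\infty$. Let $K_r$ be the closure of the union of the supports of these sections.

**Lemma 4.**

*(a) $K_r$ is a neighbourhood of $x$. For small $r$ it supports a function $\psi_r\in A$ with $\psi_r\ge0$ and $\psi_r(x)\ge c_0>0$, each of whose seminorms is bounded by a power of $1/r$.*

*(b) For real $f\in A$, $\ \sup_{K_r}|f-f(x)|\le r\sup_{K_r}|c(f)|$. In particular the sets $K_r$ shrink to $x$.*

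*Proof.* (a) Choose $g\in\mathcal G_1$ with $g\ge0$ and $g(0)>0$. Put $k_r=g(rD)\ell$ and $\psi_r=(k_r|k_r)$. Then $(v|k_r(x))=\langle\ell,g(rD)\ell\rangle$ has positive lower limit as $r\to0$, by Fatou's lemma for the spectral measure of $\ell$. Each $\|k_r\|_s$ is bounded by a power of $1/r$, and $H^\infty\to\mathcal E$ is continuous.

(b) Let $\xi\in\mathcal E$ be supported in $X^\circ\cap\{f>f(x)+\varepsilon\|c(f)\|\}$. By (FP), $(e^{itD}\xi)(x)=0$ for $|t|\le\varepsilon$. So $\xi\perp g(D)\ell$ for $g\in\mathcal G_\varepsilon$. Hence $f\le f(x)+\varepsilon\|c(f)\|$ on $K_\varepsilon$.

Now let $g\in\mathcal G_r$ and let $\varepsilon$ be small. A partition of unity in $t$ writes $g(D)\ell$ as a finite sum of terms $e^{it_jD}g_j(D)\ell$, with $g_j\in\mathcal G_\varepsilon$ and $|t_j|\le r-\varepsilon$. For $|t|\le|t_j|$, the section $e^{itD}g_j(D)\ell$ is supported in $K_r$. So (FP) applies with $M=\sup_{K_r}|c(f)|$ and gives
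$$f\le f(x)+\varepsilon\|c(f)\|+rM\quad\text{on the support of }g(D)\ell.$$
Let $\varepsilon\to0$, and repeat with $-f$. ∎

### 3.3 The dimension is locally constant

Choose real $a_1,\dots,a_n$ vanishing at $x$ whose differentials form a basis of $T_x^*$. Inverting a minor of $(V_ia_j)$ gives real $\partial_j\in\mathcal V$ with $\partial_ja_k=\delta_{jk}$ on an open neighbourhood $U$ of $x$. We shrink $U$ as needed.

**Lemma 5.** *The $da_j$ form a basis of $T_y^*$ for all $y$ near $x$.*

*Proof.* Let $\mathcal K$ be the space of derivations $Y$ with $Ya_1=\dots=Ya_n=0$ on $U$. Let $I$ be the ideal generated by all $Yf$ with $Y\in\mathcal K$ and $f\in A$. It is closed under conjugation, and by (4) its elements vanish at $x$.

We have $[\partial_j,\mathcal K]\subset\mathcal K$ and
$$Y_i:=V_i-\sum_j(V_ia_j)\partial_j\in\mathcal K.$$
Hence $V_iI\subset I$. Lemma 4(b) and induction give $\sup_{K_r}|f|=O(r^N)$ for all $f\in I$ and all $N$.

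By Lemma 4(a), the series $\sum_{k\ge k_0}\psi_{2^{-k}}Y_if$ therefore converges in $A$ for every $f\in A$. It defines a derivation. Put $\Psi=\sum_{k\ge k_0}\psi_{2^{-k}}$. This sum is finite away from $x$ and tends to $\infty$ at $x$. By (4),
$$\Psi(y)\,|Y_if(y)|\le C|c(f)(y)|\qquad(y\neq x,\ f\text{ real}).$$

Suppose that $\partial_jf(y)=0$ for all $j$. Then $V_if(y)=Y_if(y)$, so $|c(f)(y)|\le C'\Psi(y)^{-1}|c(f)(y)|$. For $y$ near $x$ this forces $df=0$ in $T_y^*$. Thus the $\partial_j$ span $T_y$. Since $\partial_ja_k=\delta_{jk}$, the lemma follows. ∎

Consequently every derivation $Y$ equals $\sum(Ya_j)\partial_j$ on $U$. So the $\partial_j$ commute on $U$. By a partition of unity, every derivation of $A$ lies in $\mathcal V$.

### 3.4 The boundary

Let $J\subset A$ be the ideal of functions vanishing on $\partial X$, and let $W_0^1$ be its closure in $W^1$.

Choose a smooth function $b$ with $b(s)=0$ for $|s|\le1$ and $b(s)=s$ for $|s|\ge2$. For real $f\in J$, the functions $\varepsilon b(f/\varepsilon)$ are supported in $X^\circ$. They are Cauchy in $W^1$ by dominated convergence, so they tend to $f$ in $W^1$. It follows that
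$$\nu_V(J)=0,\qquad W_0^1\,\mathcal E\subset\operatorname{Dom}D,\qquad A\cap W_0^1=J. \tag{5}$$
For the last equality, note that $f\mathcal E\subset\mathcal E_D$ and $f(y)\ne0$ imply $y\in X^\circ$.

From (3) and the self-adjointness of $D$ we also get:

**(∗)** *If every $\nu_V$ vanishes on the functions supported in a fixed neighbourhood of $y$, then $y\in X^\circ$.*

Call $V$ *tangent* if $\nu_V=0$. Tangent derivations form a module closed under conjugation. By (3), $V_{\xi\eta}$ is tangent when $\xi,\eta\in\mathcal E_D$.

Let $x\in\partial X$. The real tangent derivations cannot span $T_x$, since by Lemma 5 they would then generate all derivations near $x$, contradicting (∗). So they annihilate some $\zeta\neq0$ in $T_x^*$, and therefore
$$c(\zeta)F_x\perp F_x. \tag{6}$$
Since $c(\zeta)$ is invertible, $2\dim F_x\le\dim E_x$. With (2), this gives $E_x=F_x\oplus\gamma F_x$ and $2\dim F_x=\dim E_x=:2q$.

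This holds at every boundary point. So we can choose $\epsilon_1,\dots,\epsilon_{2q}\in\mathcal E$ forming an orthonormal frame on $U$, such that $\epsilon_1,\dots,\epsilon_q$ lie in $\mathcal E_D$ and span $F_y$ for $y\in U\cap\partial X$. By (5) and a partition of unity,
$$\mathcal E_D=\{\xi\in\mathcal E:\xi(y)\in F_y\text{ for all }y\in\partial X\}. \tag{7}$$

**Lemma 6.** *There is a real $\rho\in J$ with $d\rho\ne0$ at $x$. If we take $a_n=\rho$ in §3.3, then $V=\chi\partial_j$ is tangent and satisfies $VJ\subset J$ whenever $j<n$ and $\chi$ is supported in $U$.*

*Proof.* Suppose that no such $\rho$ exists. Then $(\mathcal Du)(x)=0$ for every $u\in\mathcal E$ that vanishes on $\partial X$ near $x$. Choose $\Pi\in\operatorname{End}\mathcal E$ which, on $\partial X$ near $x$, is the projection onto $F$ along $\gamma F$. Consider the continuous linear map
$$\mathcal E\to E_x/F_x,\qquad u\mapsto(\mathcal D\Pi u)(x)\bmod F_x .$$
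For $u=\xi+\gamma\eta$ with $\xi,\eta\in\mathcal E_D$, its value is $(D\xi)(x)\bmod F_x$. So it vanishes on the dense subspace $H^\infty+\gamma H^\infty$, and hence everywhere. Thus $(D\xi)(x)\in F_x$ for all $\xi\in\mathcal E_D$. But $(D+i)\mathcal E_D=\mathcal E$ by (S), so $F_x=E_x$, a contradiction.

Now take $a_n=\rho$ and write $\nu_j=\nu_{\partial_j}$. On $U$, the commutator $[\tilde\partial_j,\tilde\partial_n]$ is multiplication by a function. That function integrates to zero against all functions supported in $U\cap X^\circ$, so it vanishes on $U$. Hence, for $h$ supported in $U$,
$$\nu_j(\tilde\partial_nh)=\nu_n(\tilde\partial_jh).$$

Let $j<n$. Replacing $h$ by $\rho h$ and using (5), we get $\nu_j(h)=0$. So $\chi\partial_j$ is tangent. Replacing $h$ by $fh$ with $f\in J$, we get $\nu_n(h\,\partial_jf)=0$. If $\partial_jf(y)\ne0$ at some $y\in U$, then all the $\nu_k$ vanish near $y$, and $y\in X^\circ$ by (∗). So $\chi\partial_jf\in J$. ∎

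In particular, (6) holds with $\zeta=d\rho$ at all points of $U\cap\partial X$.

If instead $x\in X^\circ$, we take $U\subset X^\circ$ and any frame $\epsilon_\alpha\in\mathcal E_D$ orthonormal on $U$. Then every $\chi\partial_j$ with $\chi$ supported in $U$ is tangent and preserves $J$.

### 3.5 Flows

**Lemma 7.** *Let $V=\chi\partial_j$, with $\chi$ real and supported in $U$, and with $j<n$ if $x\in\partial X$. There is a flow $\phi_t$ on $X$, preserving $\partial X$, such that the maps $\alpha_tf=f\circ\phi_t$ are locally equicontinuous automorphisms of $A$ and $\frac d{dt}\alpha_tf=V\alpha_tf=\alpha_tVf$ in $A$.*

*Proof.* **Step 1: existence in $W^1$.** Let $S$ be $V$ or $\tilde V$, and put
$$L\xi=\sum_\alpha S((\epsilon_\alpha|\xi))\,\epsilon_\alpha.$$
Then $[L,f]=Vf$, so both $L$ and $[\mathcal D,L]$ are of first order. By (7) and $VJ\subset J$, the map $L$ preserves $\mathcal E_D$.

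Since $V$ is tangent, $|\operatorname{Re}\langle L\xi,\xi\rangle|\le C\|\xi\|^2$ on $\mathcal E$. Writing $DL\xi=LD\xi+[\mathcal D,L]\xi$ and using (E), we obtain the hypotheses of Lemma 3 with $k=1$.

Given $f_0\in W^1$, solve $u'=Lu$ with $u_0=f_0\epsilon_1$. Then $f(t)=f_0+(\epsilon_1|u(t)-u_0)$ equals $(\epsilon_1|u(t))$ on $U$, so it solves $f'=Sf$. It satisfies $\|f(t)\|_{W^1}\le Ce^{C|t|}\|f_0\|_{W^1}$. Such solutions are unique, by the $L^2$ energy estimate.

If $f_0\in W_0^1$, we may use the last frame vector in place of $\epsilon_1$. By (7), this shows that $f(t)\in W_0^1$.

Let $\alpha_t$ be the solution group for $S=V$. It is locally bounded on $L^2$ and on $W^1$, and it preserves $W_0^1$.

**Step 2: a commutation formula.** Let $f(s)=\alpha_sf_0$, and let $g(s)\in W_0^1$ solve $g'=\tilde Vg$. Since $V$ is tangent, $\int g(s)\,\alpha_sw\,d\mu$ is constant in $s$ for $w\in W^1$, and hence for $w\in L^2$.

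Both $f$ and $g$ are locally Lipschitz in $L^2$ and weakly continuous in $W^1$. Integrating by parts in the difference quotients gives, for almost every $s$,
$$\frac d{ds}\int g\,V_if\,d\mu=\int\big(\tilde Vg\,V_if-\tilde V_ig\,Vf\big)d\mu=\int g\,[V_i,V]f\,d\mu .$$
The last equality holds on $J\times A$ by (5). It extends to $W_0^1\times W^1$ because $[V_i,V]=\sum_kb_{ik}V_k$ with $b_{ik}\in A$. Since $g(t)$ can be any element of the dense subspace $W_0^1\subset L^2$,
$$V_i\alpha_tf_0=\alpha_tV_if_0+\int_0^t\alpha_{t-s}\sum_kb_{ik}V_k\alpha_sf_0\,ds. \tag{8}$$

**Step 3: smoothness.** Suppose that $\alpha_t$ is locally bounded on $W^k$, and let $f_0\in W^{k+1}$. Equation (8) is a Volterra equation for $(V_i\alpha_tf_0)_i$. Its unique locally bounded $L^2$ solution is the Picard series, which converges in $W^k$. So $\alpha_t$ is locally bounded on $W^{k+1}$.

By Lemma 1, $\alpha_t$ preserves $A$. The equation then makes $t\mapsto\alpha_tf$ smooth in $A$. By uniqueness, $\alpha_t$ is a $*$-automorphism commuting with $V$. It preserves spectra, and hence the sup norm, so it comes from a flow on $X$. It preserves $A\cap W_0^1=J$, so the flow preserves $\partial X$. ∎

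### 3.6 Charts

Take $\chi=1$ near $x$, and let $\alpha^j_t,\phi^j_t$ be the flows of Lemma 7. Since $[\partial_k,\chi\partial_j]=0$ near $x$, differentiating $\alpha^j_{t-s}\partial_k\alpha^j_sf$ in $s$ gives
$$\partial_k\alpha^j_tf=\alpha^j_t\partial_kf \tag{9}$$
on a fixed neighbourhood of $x$, for all small $t$ and all $f\in A$.

We prove that $a$ is a chart, first for interior points and then for boundary points. In both cases we need a curve $\beta$ with $\beta(0)=x$ and $(f\circ\beta)'=(\partial_nf)\circ\beta$ for all $f\in A$. For $x\in X^\circ$, take $\beta(t)=\phi^n_t(x)$.

For $x\in\partial X$, the interior case tells us that $U\cap X^\circ$ is a manifold, on which $\partial_n$ is a smooth vector field with $\partial_n\rho=1$. So points with $\rho\ne0$ accumulate at $x$. After changing the sign of $\rho$ if necessary, points $y$ with $\rho(y)>0$ do.

Along the forward integral curve from such a $y$, the function $\rho$ increases and $\chi$ changes at a bounded rate. For $y$ near $x$, the curve therefore stays in the compact set $\{\chi\ge\frac12,\ \rho\ge\rho(y)\}\subset U\cap X^\circ$ for a time $\varepsilon$ independent of $y$. Each $f\in A$ is equi-Lipschitz along these curves. Their limit along an ultrafilter converging to $x$ is the required curve $\beta:[0,\varepsilon]\to X$.

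Let $\Omega$ be a small closed ball about $0\in\mathbb R^n$, intersected with $\{s_n\ge0\}$ if $x\in\partial X$. Define
$$\sigma(s)=\phi^1_{s_1}\circ\dots\circ\phi^{n-1}_{s_{n-1}}(\beta(s_n)),\qquad s\in\Omega.$$
If $n=0$, put $\sigma(0)=x$. By (9),
$$\frac{\partial}{\partial s_j}(f\circ\sigma)=(\partial_jf)\circ\sigma\qquad(f\in A).$$
Hence every $f\circ\sigma$ is smooth, and $a\circ\sigma=\mathrm{id}$. In the boundary case, $\sigma(s)\in\partial X$ exactly when $s_n=0$.

It remains to prove that $\sigma(\Omega)$ is a neighbourhood of $x$. In the frame $\epsilon_\alpha$, the operator $\mathcal D$ equals $\sum c(a_j)\partial_j$ plus a matrix over $A$. For $\xi\in H^\infty$, the smooth function $u(t,s)=(e^{itD}\xi)(\sigma(s))$ therefore solves a symmetric hyperbolic system
$$\partial_tu=\sum_jA_j(s)\frac{\partial u}{\partial s_j}+A_0(s)u,\qquad A_j=i\,c(a_j)\circ\sigma=A_j^*\quad(j\ge1).$$
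In the boundary case, (6) gives $(u|A_nu)=0$ on $\{s_n=0\}$. So there is no energy flux through that face.

The usual energy estimate on cones now gives $r>0$, independent of $\xi$, such that $\xi|_{\sigma(\Omega)}=0$ implies $u(t,0)=0$ for $|t|<r$. Thus, for $g\in\mathcal G_r$, the section $g(D)\ell$ is orthogonal to all sections supported in $X^\circ\setminus\sigma(\Omega)$. Hence $K_r\subset\sigma(\Omega)$. By Lemma 4, $a$ is a chart.

Lemma 2 now applies. The operator $\mathcal D$ is elliptic by §3.1, and $F$ is a smooth subbundle by §3.4. The space $\mathcal E_D$ in (7) is a core for $D$. On it, by (E), the graph norm is equivalent to the first Sobolev norm. Hence $D=\mathcal D_F$.

Finally, let $\zeta'\ne0$ be cotangent to $\partial X$ at $y$. Let $E^+(\zeta')\subset E_y$ be the space of initial values of decaying solutions of the model equation on the half-line. Testing the a priori estimate on rescaled model solutions gives $F_y\cap E^+(\zeta')=0$, as usual (see [13, §20.1]). Since $\dim E^+(\zeta')+\dim E^+(-\zeta')=2q$ and $\dim F_y=q$, we get $E_y=F_y\oplus E^+(\zeta')$. This is the Shapiro–Lopatinski condition. So the triple is geometric.

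### 3.7 The converse

Let $D=P_F$ be geometric, and write $W^k(M,E)$ for the ordinary Sobolev spaces. Elliptic regularity [13, §20.1] says that $u\in\operatorname{Dom}D$ and $Du\in W^k(M,E)$ imply $u\in W^{k+1}(M,E)$, with the corresponding estimate. Hence
$$H^k=\{u\in W^k(M,E):P^ju|_{\partial M}\in F\text{ for }j<k\}.$$

Let $\rho$ be a boundary defining function and put $\gamma=[P,\rho]$. By Green's formula, self-adjointness gives $\gamma F=F^\perp$. So $E|_{\partial M}=F\oplus\gamma F$. We claim that $\mathcal E^k=W^k(M,E)$.

Since $\gamma$ is invertible on $\partial M$, the trace theorem lets us prescribe the traces $P^ju|_{\partial M}\in W^{k-j-1/2}$, $j<k$, arbitrarily. If the traces of $u$ of order less than $j$ vanish, then so do those of $\gamma u$, and $P^j(\gamma u)|_{\partial M}=\gamma P^ju|_{\partial M}$.

For such a $u$, write $P^ju|_{\partial M}=f+\gamma f'$ with $f,f'$ sections of $F$. Choose $\xi,\eta\in H^k$ whose $j$-th traces are $f,f'$ and whose other traces vanish. Then the traces of $u-\xi-\gamma\eta$ of order at most $j$ vanish. After $k$ steps the remainder lies in $H^k$. This proves the claim.

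Thus $\mathcal E=C^\infty(M,E)$. Axioms (O) and (F) are clear, and (S) holds with $\mathcal D=P$. First-order maps on $\mathcal E$ are differential operators of order at most one, so (E) is the elliptic estimate. Theorem A is proved. ∎

The same argument works for any smooth $\gamma$ that anticommutes with $[P,\rho]$ on $\partial M$ and satisfies $E|_{\partial M}=F\oplus\gamma F$. For the chiral boundary conditions of [4, 5], one may therefore take $\gamma$ to be the chirality grading.

## 4. Proof of Theorem B

Assume (O), (R) and (F), with $\mathcal E=H^\infty$. Then $X^\circ=X$. We no longer have (E), and $c(a)^2$ need not be scalar.

### 4.1 The calculus

Let $op^k$ be the space of operators that are bounded $H^{s+k}\to H^s$ for all real $s$. Put
$$OP^0=\bigcap_j\operatorname{Dom}\delta^j,\qquad OP^k=OP^0(1+D^2)^{k/2}.$$
We use the following standard facts ([11, Appendix B], [2, §§2 and 13]).

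- $\bigcup OP^k$ is a filtered $*$-algebra, with $OP^k\subset op^k$ and $D\in OP^1$.
- $\delta(OP^k)\subset OP^k$ and $[D^2,OP^k]\subset OP^{k+1}$.
- $OP^0$ is stable under smooth functions of commuting self-adjoint elements.

Let $\mathcal R=\operatorname{End}\mathcal E\cap\bigcup_kOP^k$, and let $Z$ be the intersection of $OP^0$ with the centre of $\mathcal R$. Then $Z$ is a commutative $*$-algebra containing $A$, and it is stable under smooth functional calculus. Braces denote anticommutators.

**Lemma 8.** *$\mathcal R\subset op^0$, and $\{c(a),c(b)\}\in Z$ for $a,b\in A$.*

*Proof.* Let $T\in\mathcal R\cap OP^k$, with $k\ge0$. Let $\Delta_i$ be the spectral projection of $|D|$ on $[2^i-1,2^{i+1}-1)$. For $|i-j|\ge2$, the gap between these intervals gives
$$\|\Delta_iT\Delta_j\|\le C_N2^{-N\max(i,j)}\|\Delta_i\delta^N(T)\Delta_j\|\le C_N'2^{(k-N)\max(i,j)}$$
for every $N$. The remaining blocks are bounded by $\|T\|$. So $T\in op^0$.

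For real $a$ we have $e^{-i\lambda a}De^{i\lambda a}=D+i\lambda c(a)$. For $\xi\in H^\infty$, the vector
$$e^{-i\lambda a}\big(\operatorname{ad}(D^2)^jT\big)e^{i\lambda a}\xi$$
is therefore $O(\lambda^{k+j})$. It is also a polynomial in $\lambda$, whose coefficient of $\lambda^{2j}$ is $(\operatorname{ad}(-c(a)^2)^jT)\xi$. For $j>k$ this coefficient must vanish. In each fibre $\operatorname{ad}(c(a)^2)$ is diagonalizable, so $[c(a)^2,T]=0$. Now polarize. ∎

Let $\tilde X$ be the spectrum of the norm closure of $Z$. It maps to $X$. The *support* of $\ell\in H^{-\infty}$ is the common zero set in $\tilde X$ of the ideal $\{z\in Z:z\ell=0\}$.

Let $P\in OP^1$ be symmetric, with $[P,Z]\subset\mathcal R$. Then $P$ does not enlarge supports. Since $[(1+D^2)^k,P]\in OP^{2k}$, Lemma 3 gives a unitary group $e^{itP}$. With duality, it is locally bounded on $H^k$ for every integer $k$. By (FP) and duality, it moves a support contained in a given compact set into any prescribed neighbourhood of that set, for all sufficiently small $|t|$. For $g\in\mathcal G_\varepsilon$, every $P^jg(P)$ is bounded on every $H^k$.

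### 4.2 Splitting $D$ near a point

Fix $x\in X$ and a joint eigenspace $E'\subset E_x$ of $Z$, with character $\tilde x\in\tilde X$. Choose a real $z_0\in Z$ such that $z_0(x)$ is the projection onto $E'$. For $y$ near $x$, the spectral subspaces $E'_y$ of $z_0(y)$ for $(\frac12,\infty)$ form a continuous subbundle of rank $\dim E'$. As $y\to x$, the supports of the $\ell_{y,w}$ with $w\in E_y'$ tend to $\tilde x$.

The space $E'$ is invariant under every $c(f)(x)$. For real $f$ and $w\in E'$,
$$|c(f)(x)w|^2=-\tilde x(c(f)^2)\,|w|^2.$$
Choose real $a_1,\dots,a_n\in A$, vanishing at $x$, that form an orthonormal basis for the quadratic form $-\tilde x(c(f)^2)$ modulo its kernel. **We will prove that $a$ is a chart at $x$.**

The matrix $(V_ia_j(x))$ has rank $n$, so there are real $\partial_j\in\mathcal V$ with $\partial_ja_k=\delta_{jk}$ near $x$. Let $b_r$ be a smooth nondecreasing function with $|b_r|\le2r$ and $b_r'=1$ on $[-r,r]$. For a cutoff $\chi_1\ge0$ supported near $x$, integration by parts gives
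$$\int\chi_1\prod_jb_r'(a_j)\,d\mu=\int\chi_1\,\partial_1\cdots\partial_n\prod_jb_r(a_j)\,d\mu=O(r^n).$$
So we can fix a real $\chi\in A$, equal to $1$ near $x$, with
$$\mu(\operatorname{supp}\chi\cap\{|a|\le r\})\le Cr^n. \tag{10}$$

Put $c_j=c(a_j)$, $B_j=[D^2,a_j]=\{D,c_j\}$ and $G_{jk}=\{c_j,c_k\}\in Z$. The matrix $G$ is invertible near $\tilde x$. Choose a real $\theta\in Z$ equal to $1$ on an open neighbourhood $\tilde U$ of $\tilde x$. Take it supported where $G$ is invertible and over the interior of $\{\chi=1\}$. Let $(b_{jk})=\theta G^{-1}\in M_n(Z)$, and define
$$L_j=\tfrac12\sum_k\{b_{jk},B_k\},\qquad D'=\tfrac12\{\theta,D\}-\tfrac12\sum_j\{c_j,L_j\}.$$
The operators $iL_j$ and $D'$ are symmetric and lie in $OP^1$. Since $[B_k,f]=\{c(f),c_k\}$, for $f\in A$ we have
$$[L_j,f]=\sum_kb_{jk}\{c(f),c_k\},\qquad [D',f]=\theta c(f)-\sum_jc_j[L_j,f]. \tag{11}$$
In particular $[L_j,a_k]=\theta\delta_{jk}$, and $D'$ commutes with every $a_k$ and with $\chi$.

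For $T\in\mathcal R$ and $z\in Z$, Lemma 8 and the Jacobi identity show that $[B_k,T]$ and $[D,z]$ commute with $A$. So they lie in $\mathcal R$, and then so do $[L_j,T]$ and $[D',z]$. Thus the last paragraph of §4.1 applies to $iL_j$ and $D'$.

Next, $[D,B_k]=[D^2,c_k]\in OP^1$, so $[D,L_j]\in op^1$. Hence
$$[L_j,B_k]=\{[L_j,D],c_k\}+\{D,[L_j,c_k]\}\in op^1,$$
and $[L_j,L_k]\in op^1$. Modulo $op^0$ we have $D'\equiv\theta D-\sum c_jL_j$ and $\sum_jG_{jk}L_j\equiv\theta B_k$. Squaring gives, modulo $op^1$,
$$D'^2\equiv\theta^2D^2-\theta\sum_jB_jL_j+\tfrac12\sum_{j,k}G_{jk}L_jL_k\equiv\theta^2D^2-\tfrac12\theta\sum_jL_jB_j. \tag{12}$$

Every real $f$ is a linear combination of the $a_j$ plus some $f_0$ with $c(f_0)(x)|_{E'}=0$. By (11), $[D',f](x)$ vanishes on $E'$. So for $w\in E'$,
$$\langle D'\ell_{x,w},f\xi\rangle=f(x)\langle D'\ell_{x,w},\xi\rangle.$$
Hence $D'\ell_{x,w}=\ell_{x,w'}$ for some $w'\in E_x$. Since $D'$ does not enlarge supports, $w'\in E'$. We may therefore fix an eigenvector
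$$\ell_x=\ell_{x,w}\ne0,\qquad w\in E',\qquad D'\ell_x=\lambda_0\ell_x. \tag{13}$$

### 4.3 A monotonicity estimate

By (10), the measures $r^{-n}1_{\{|a|\le r\}}\chi^2\mu$ have a weak limit $\mu_0$ along some ultrafilter $r\to0$. It is carried by $\{a=0\}$. Regard $\mathcal F=L^2(X,E,\mu_0)$ as a subspace of $H^{-\infty}$, by integration against $\mu_0$.

Since $e^{itD'}$ commutes with $\chi$ and with the $a_j$, it preserves each $\|1_{\{|a|\le r\}}\chi\xi\|$. Hence it restricts to a strongly continuous unitary group on $\mathcal F$.

For open $O\subset\tilde U$ and $s\in\mathbb R^n$, put
$$\Lambda_s(O)=\{\ell\in H^{-\infty}:\operatorname{supp}\ell\subset O,\ a_j\ell=s_j\ell\text{ for all }j\}.$$

**Proposition 9.** *Let $m\ge2$ be an integer and $\ell\in\Lambda_0(\tilde U)$. Suppose that $D'^{2j}\ell\in H^{1-m}$ for $0\le j\le m$. Then $\ell\in\mathcal F$, and*
$$\|\ell\|_{\mathcal F}\le C_m\sum_{j=0}^m\|D'^{2j}\ell\|_{-m}.$$

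*Proof.* For $0<r\le1$, put $N=1+r^2D^2$ and $\|u\|_{r,s}=\|N^{s/2}u\|$. For $P\in op^k$ with $k\ge0$,
$$\|r^kPu\|_{r,s}\le C\|u\|_{r,s+k} \tag{14}$$
uniformly in $r$. For $s\ge0$ this follows from $\|u\|_{r,s}\asymp\|u\|+r^s\|u\|_s$. It follows for $s\le-k$ by duality, and for the remaining $s$ by interpolation.

Put $Q(r)=\|\ell\|_{r,-m}^2$. Since $a_j\ell=0$, $\theta\ell=\ell$ and $[L_j,a_j]=\theta$,
$$nQ=\sum_j\langle\ell,L_j[a_j,N^{-m}]\ell\rangle.$$
Expanding the commutator twice gives
$$[a_j,N^{-m}]=mr^2B_jN^{-m-1}-r^4\sum_{1\le l\le i\le m}N^{-l}[D^2,B_j]N^{l-m-2}.$$
By (14), the double sum contributes $O(r)Q$. In the first term use (12), whose error also contributes $O(r)Q$. We obtain
$$nQ=2mr^2\langle\ell,D^2N^{-m-1}\ell\rangle-2mr^2\langle D'^2\ell,N^{-m-1}\ell\rangle+O(r)Q.$$
The first term on the right equals $-rQ'(r)$. So $\Theta_\ell(r)=r^{n/2}\|\ell\|_{r,-m}$ satisfies
$$|\Theta_\ell'(r)|\le C\,\Theta_\ell(r)+mr\,\Theta_{D'^2\ell}(r).$$
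By Gronwall's inequality,
$$\Theta_\ell(r)\le C\|\ell\|_{-m}+C\int_r^1t\,\Theta_{D'^2\ell}(t)\,dt.$$

The same inequality holds for each $D'^{2j}\ell$ with $j<m$. Start from the trivial bound $\Theta_{D'^{2m}\ell}(r)\le r^{-m}\|D'^{2m}\ell\|_{-m}$. Each application gains at least one power of $r$. After $m$ steps,
$$\sup_{0<r\le1}\Theta_\ell(r)\le C\sum_{j=0}^m\|D'^{2j}\ell\|_{-m}. \tag{15}$$

Choose a smooth function $\varphi$ supported in the unit ball of $\mathbb R^n$, with $\varphi(0)=1$. For $\xi\in H^\infty$,
$$|\langle\ell,\xi\rangle|=|\langle\ell,\varphi(a/r)\chi\xi\rangle|\le\Theta_\ell(r)\,r^{-n/2}\|\varphi(a/r)\chi\xi\|_{r,m}.$$
In the Leibniz expansion of $(rD)^k\varphi(a/r)\chi\xi$, the terms in which all derivatives fall on $\varphi(a/r)$ are bounded pointwise by $C1_{\{|a|\le r\}}|\chi\xi|$. The other terms are $O_\xi(r)$ and are supported in $\operatorname{supp}\chi\cap\{|a|\le r\}$. By (10),
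$$r^{-n/2}\|\varphi(a/r)\chi\xi\|_{r,m}\le Cr^{-n/2}\|1_{\{|a|\le r\}}\chi\xi\|+O_\xi(r).$$
Along the ultrafilter, the right side tends to $C\|\xi\|_{L^2(\mu_0)}$. Now (15) and the Riesz representation theorem finish the proof. ∎

In particular, $g(D')\ell\in\mathcal F$ whenever $\ell\in\Lambda_0(\tilde U)$ and $g\in\mathcal G_\varepsilon$, with $\varepsilon$ small enough that the support stays in $\tilde U$.

### 4.4 The point is isolated in its fibre

**Lemma 10.** *The point $x$ is isolated in $\{a=0\}$.*

*Proof.* By (13) and Proposition 9, $\ell_x\in\mathcal F$. As an element of $\mathcal F$ it is supported at $x$. It is an eigenvector of the unitary group $e^{itD'}$, so $\lambda_0$ is real.

Suppose that points $y\ne x$ with $a(y)=0$ accumulate at $x$. Put $\ell_y=\ell_{y,w_y}$, where $w_y\in E_y'$ and $w_y\to w$. Fix a small $\varepsilon$ and $g\in\mathcal G_\varepsilon$ with $g(\lambda_0)\ne0$.

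By Proposition 9, the vectors $g(D')\ell_y$ are bounded in $\mathcal F$ for $y$ near $x$. They converge to $g(\lambda_0)\ell_x$ when tested on $H^\infty$, and hence weakly in $\mathcal F$. Therefore
$$\langle g(D')\ell_y,\ell_x\rangle_{\mathcal F}\ne0$$
for some such $y\ne x$.

Fix this $y$. Choose $h\in\mathcal G_{\varepsilon'}$ with $h(\lambda_0)\ne0$, and with $\varepsilon'$ so small that $h(D')\ell_y$ lies in $\mathcal F$ and vanishes near $x$. Then
$$\overline{h(\lambda_0)}\,\langle g(D')\ell_y,\ell_x\rangle_{\mathcal F}=\langle h(D')g(D')\ell_y,\ell_x\rangle_{\mathcal F}=\overline{g(\lambda_0)}\,\langle h(D')\ell_y,\ell_x\rangle_{\mathcal F}=0.$$
This is a contradiction. ∎

### 4.5 The chart

Only finitely many points of $\tilde X$ lie over $x$, since any such character factors through the action of $Z$ on $E_x$. By Lemma 10, we can therefore choose open neighbourhoods $O_3\Subset O_2\Subset O_1\subset\tilde U$ of $\tilde x$ such that $\tilde x$ is the only zero of $a$ in $O_1$.

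Let $\ell\in\Lambda_0(O_2)$. For small $\varepsilon$ and $h\in\mathcal G_\varepsilon$, the vector $h(D')\ell$ lies in $\mathcal F$ and is supported at $\tilde x$. So it equals $\ell_{x,v}$ for some $v\in E'$. Letting $h(D')\ell\to\ell$, we get
$$\dim\Lambda_0(O_2)=\dim E'.$$

As long as the support of $e^{tL_j}\ell$ stays in $\tilde U$,
$$\frac d{dt}\,e^{-tL_j}a_ke^{tL_j}\ell=-\delta_{jk}\ell.$$
So for small $s$, the invertible operator $U_s=e^{s_1L_1}\cdots e^{s_nL_n}$ maps $\Lambda_s(O_3)$ into $\Lambda_0(O_2)$. Hence $\dim\Lambda_s(O_3)\le\dim E'$.

For $y$ in a small neighbourhood $O$ of $x$, the space $\Lambda_{a(y)}(O_3)$ contains $\ell_{y,v}$ for all $v\in E_y'$. Counting dimensions gives
$$\Lambda_{a(y)}(O_3)=\{\ell_{y,v}:v\in E_y'\}. \tag{16}$$
Therefore $a$ is injective on $O$.

Conversely, for small $s$ the vector $\ell_s=U_s^{-1}\ell_x$ is a nonzero element of $\Lambda_s(O_3)$ supported over $O$. So there is a point $y(s)\in O$ with $a(y(s))=s$. By (16), $\ell_s$ is an evaluation at $y(s)$. Choose $\xi\in H^\infty$ with $\langle\ell_x,\xi\rangle\ne0$. Then
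$$f(y(s))=\frac{\langle\ell_s,f\xi\rangle}{\langle\ell_s,\xi\rangle}\qquad(f\in A)$$
is a smooth function of $s$ on a fixed neighbourhood of $0$. Hence $a$ is a chart at $x$.

By Lemma 2, $X$ is a closed manifold, $A=C^\infty(X)$, $\mu$ is a smooth positive density, and $D$ is a differential operator on its core $C^\infty(X,E)$. The $da_j$ form a basis of the cotangent space at $x$, and
$$\Big|\sum_j\zeta_jc_j(x)v\Big|=|\zeta|\,|v|\qquad(\zeta\in\mathbb R^n,\ v\in E').$$
The joint eigenspace $E'$ was arbitrary, so $D$ is elliptic. Theorem B is proved. ∎

### 4.6 Proof of Corollary C

Theorem B gives $A=C^\infty(M)$ with $D$ elliptic. By Weyl's law, the dimension axiom bounds the dimension of each component by $p$. The Dixmier trace measure would vanish on a component of smaller dimension, whereas $\mu$ has full support. So every component has dimension $p$.

Let $\mathbf c=\sum a_0\otimes\dots\otimes a_p$ be the orientation cycle, and put
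$$\omega=\sum a_0\,da_1\otimes\dots\otimes da_p.$$
For a vector field $V$, the cochain $(a,b)\mapsto Va\,Vb$ is the Hochschild coboundary of $-\frac12V^2$. Its cup products with derivations are again coboundaries, so they vanish on $\mathbf c$. Thus $\omega$ vanishes when two adjacent arguments coincide, and $\omega$ is a complex $p$-form.

The operator $\sum a_0c(a_1)\cdots c(a_p)$ is the image of $\omega$ under the symbol map. By the orientability axiom it is self-adjoint and invertible. The image $T$ of any real $p$-form satisfies $T^*=(-1)^{p(p+1)/2}T$. So, according to this sign, the operator is the image of $\operatorname{Re}\omega$ or of $i\operatorname{Im}\omega$. That real form vanishes nowhere, and it orients $M$. ∎
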